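\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Nm}{\mathrm N}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
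\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}

\begin{document}
\title{A subconvex bound for $\GL_n\times\GL_n$\\ in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ and $\sigma$ be unitary cuspidal representations of $\GL_n$ over a
number field, with given archimedean components. Suppose that both have
vectors fixed by the principal congruence subgroup of a powerful ideal $\fq$.
We prove that
$L(\frac12,\pi\times\tilde\sigma)\ll\Nm\fq^{\,n^2/4-\delta+\eps}$ with
$\delta=\frac1{8(n+1)}$, and with $\delta=\frac16$ if $\fq$ is a cube.

This solves the subconvexity problem for $\GL_n\times\GL_n$ at powerful level,
in every rank, when the conductor does not drop. Both representations and the
set of ramified primes may vary. We assume neither temperedness nor
self-duality.
\end{abstract}
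\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $F$ be a number field with integers $\cO$ and adeles $\A$, and let
$n\geq2$. We say that an automorphic representation of $\GL_n(\A)$ \emph{has
level} $\fq\subset\cO$ if it contains a non-zero vector fixed by the principal
congruence subgroup $K(\fq)\subset\GL_n(\widehat\cO)$. The ideal $\fq$ need
not be minimal. It is \emph{powerful} if $\fp^2\mid\fq$ for every prime
$\fp\mid\fq$. Our $L$-functions do not include archimedean factors. We prove
the following bound.

\begin{theorem}\label{Goal}
Let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of
$\GL_n(\A)$ of powerful level $\fq$. Then
$$L(\tfrac12,\pi\times\tilde\sigma)\ll
\Nm\fq^{\,\frac{n^2}4-\frac1{8(n+1)}+\eps}.$$
If $\fq$ is a cube, then
$$L(\tfrac12,\pi\times\tilde\sigma)\ll\Nm\fq^{\,\frac{n^2}4-\frac16+\eps}.$$
The implied constants depend only on $F$, $n$, $\eps$, $\pi_\infty$ and
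$\sigma_\infty$.
\end{theorem}

By rounding up the exponent, the second bound applies to all powers of a fixed
prime. For spherical Maass forms over $\Q$, the constants are uniform when the
spectral parameters are bounded (Remark \ref{Maass}).

The conductor $\mathfrak c$ of $\pi\times\tilde\sigma$ divides $\fq^{n^2}$,
and the convexity bound is $\Nm\mathfrak c^{1/4+\eps}$. Thus Theorem
\ref{Goal} is subconvex whenever $\Nm\mathfrak c\gg\Nm\fq^{\,n^2-\delta}$ for
a fixed $\delta<\frac1{2(n+1)}$. For example, $\mathfrak c=\fq^{n^2}$ if at
each $\fp^r\|\fq$ the two local components are induced from characters
$\chi_i$ and $\chi'_j$ such that every $\chi_i/\chi'_j$ has conductor $\fp^r$.
The same holds if one component is unramified and the other is supercuspidal
of conductor $\fp^{nr}$. Character twists give another example.

\begin{corollary}
Fix unitary cuspidal $\pi$ and $\sigma$ on $\GL_n(\A)$. Let $\chi$ be a Hecke
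character of finite order and powerful conductor $\fq$. Then
$L(\frac12,(\pi\otimes\chi)\times\tilde\sigma)$ satisfies the bounds of
Theorem \ref{Goal}, with constants independent of $\chi$.
\end{corollary}

Indeed, if $\pi$ and $\sigma$ have level $\mathfrak n$, then $\pi\otimes\chi$
and $\sigma$ have level $\fq\mathfrak n^3$, and there are finitely many
possibilities for $\chi_\infty$.

For $n=2$ and fixed $\sigma$, subconvexity in all aspects is due to Michel and
Venkatesh \cite{MV}. Humphries and Yang \cite{HY} gave an explicit exponent,
and Hu, Michel and Nelson \cite{HMN} allowed joint ramification. In arbitrary
rank, Nelson \cite{Ne1,Ne2} treated $\mathrm U_{n+1}\times\mathrm U_n$ and
standard $L$-functions in the spectral aspect. The results closest to ours are
those of Marshall \cite{Mar} and of Hu and Nelson \cite{HN}. They concern
definite unitary groups $\mathrm U_{n+1}\times\mathrm U_n$, and levels that
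are even powers of one prime, which is fixed in \cite{Mar} and varies in
\cite{HN}.

For $\GL_n\times\GL_n$ with $n\geq3$, there are the logarithmic savings of
Soundararajan and Thorner \cite{ST} and the second moment estimates of Blomer
\cite{Blo} and Jana \cite{Jan}. To our knowledge, no power saving for general
pairs has appeared. Our method does not reach squarefree levels, or pairs
whose conductor drops substantially.

\subsection{A sharper form of the main theorem}
For a place $v$ with $\fp_v^{r_v}\|\fq$, $r_v\geq2$, put
$$\nu_v:=\lceil r_v/3\rceil,\qquad k_v:=r_v-2\nu_v .$$
Then $k_v=0$ if $r_v\in\{2,4\}$, and $k_v\geq r_v/7$ otherwise. Let
$q_v:=\Nm\fp_v$ and
$$T:=\Nm\fq,\qquad T_0:=\prod_{v\mid\fq,\ k_v=0}q_v^{r_v},\qquad
T_1:=\prod_{v\mid\fq}q_v^{k_v}.$$

\begin{theorem}\label{Main}
Under the assumptions of Theorem \ref{Goal},
$$L(\tfrac12,\pi\times\tilde\sigma)\ll
T^{\frac{n^2}4+\eps}\;T_0^{-\frac1{8(n+1)}}\;T_1^{-\frac12}.$$
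\end{theorem}

This implies Theorem \ref{Goal}, because $T_1^{1/2}\geq(T/T_0)^{1/14}$ and
$14<8(n+1)$, while $T_1=T^{1/3}$ for a cube.

\subsection{Sketch of the proof}
We use the Rankin--Selberg period $\int\varphi\,\overline{\varphi'}\,\theta$,
where $\varphi\in\pi$, $\varphi'\in\sigma$, and $\theta$ is the theta series
of a Schwartz function on $\A^n$. We construct test vectors for which the
local integrals have total size $T^{-n^2/4}T_1^{n/4}$. After amplifying
$\theta$ by central translations, we remove $\varphi$ by the Cauchy--Schwarz
inequality. It remains to bound $\int|\varphi'|^2|\theta|^2$.

A partial Fourier transform expresses $|\theta(g)|^2$ as a sum over pairs
consisting of a vector and a covector. The terms in which one of them vanishes
are made small by the amplifier. In the other terms we average over the center,
which does not change $|\varphi'|^2$. This produces Kloosterman sums when
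$k_v=0$ and sparse congruence conditions when $k_v>0$.

We are left with counting pairs of short vectors in two lattices that depend
on $g$, on average with respect to $|\varphi'|^2dg$. The key lemma says that
if the product of the densities of the lattices is $w$, then the average
number of pairs is essentially at most $w+w^{1/2}$. For a single lattice, the
average number of short vectors is controlled by the Rankin--Selberg integral
of $\sigma\times\tilde\sigma$ near $s=1$. There the local integrals do not
depend on the choice of a unit vector, by Bernstein's theorem \cite{Ber}.
Applying this to a lattice and to its dual, we bound the variance, and the key
lemma follows.

Several ingredients come from earlier work. Amplification is taken from
\cite{DFI}, and its combination with the Cauchy--Schwarz inequality for
periods from \cite{Ven,MV}. The norm of the product of a cusp form and a
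mirabolic Eisenstein series is studied in \cite{Blo,Jan}. The expansion of
$|\theta|^2$ is a change of model for the Weil representation, as in
\cite{Liu}. Our Whittaker functions are variants of Howe vectors and of the
microlocalized vectors of \cite{NV,Ne2,Mar,HN}; in particular, companion
matrices play a similar role in \cite{Ne2}. The choice of $\nu_v$ is that of
the $q$-analogue of van der Corput's method \cite{HB}.

\section{Preliminaries and notation}

\begin{notation}
Let $G:=\GL_n$ and $[G]:=G(F)\backslash G(\A)$. Vectors are rows,
$e:=(0,\dots,0,1)$, and $x\cdot y:=\sum x_iy_i$. Let $P$ be the stabilizer of
$e$, let $U$ be the upper unipotent subgroup, and put
$g^\iota:={}^tg^{-1}$ and $\varphi^\iota(g):=\varphi(g^\iota)$. We regard
$F_\infty^n$ as a Euclidean space of dimension $d:=n[F:\Q]$, with
$|x|^2=\mathrm{Tr}(x\cdot\bar x)$.

Let $\psi$ be the standard character of $F\backslash\A$ and $\fd$ the
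different. At a finite place, $\fd^{-1}\cO_v$ is the largest ideal on which
$\psi_v$ is trivial. For $u\in U$ put $\psi(u):=\psi(\sum u_{i,i+1})$.
Additive measures are self-dual. Both locally and globally, define
$$\widehat\Phi(b):=\int\Phi(x)\psi(x\cdot b)\,dx,\qquad
A_{\Phi,\Phi'}(a,b):=\int\Phi(x+a)\overline{\Phi'(x)}\,\psi(x\cdot b)\,dx .$$
The annihilator $\Lambda^\perp$ of an open compact subgroup $\Lambda$
satisfies $\vol\Lambda\cdot\vol\Lambda^\perp=1$.
\end{notation}

\begin{notation}
Fix $0<\eps<1/10$. Constants implied by $\ll$ may depend on
$F,n,\eps,\pi_\infty,\sigma_\infty$. Constants implied by $O(\cdot)$ in an
exponent of $T$ depend only on $F$ and $n$. We write $X\lle Y$ for
$|X|\ll T^{O(\eps)}Y$. In particular $\prod_{v\mid\fq}(Cr_v)\lle1$ for every
constant $C$.
\end{notation}

Multiplying $\fq$ by the cube of a fixed ideal changes $T,T_0,T_1$ by bounded
factors. We therefore assume that $T$ is large and that every prime dividing
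$\fd$ divides $\fq$. Let $S$ consist of the infinite places and the places
dividing $\fq$. For $v\mid\fq$ let $Q_v$ be the norm of
$\fp_v^{r_v}\fd\cO_v$, so that $\prod Q_v\asymp T$.

For $v\in S$, fix a right invariant measure $dp$ on $U_v\backslash P_v$. For
$x\neq0$, let $g_x$ be any element of $G_v$ with $eg_x=x$. For Whittaker
functions $W,W'$ and a Schwartz function $\Phi$ on $F_v^n$, put
\begin{equation}\label{Zdef}
Z_v(s,W,W',\Phi):=\int_{F_v^n}\Phi(x)\int_{U_v\backslash P_v}
W(pg_x)\overline{W'(pg_x)}\,|\det pg_x|^{s-1}\,dp\,dx
\end{equation}
and $\|W\|^2:=\int_{U_v\backslash P_v}|W|^2dp$. The integral \eqref{Zdef}
equals $\int_{U_v\backslash G_v}W\overline{W'}(g)\Phi(eg)|\det g|^sdg$ for a
suitable invariant measure. We give $G(\A)$ the Haar measure compatible with
these measures, with the standard ones outside $S$, and with
$\vol(U(F)\backslash U(\A))=1$. Put
$$\theta_\Phi(g):=|\det g|^{1/2}\sum_{\xi\in F^n\setminus0}\Phi(\xi g),\qquad
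I(s,\varphi,\varphi',\Phi):=\int_{[G]}\varphi\,\overline{\varphi'}\,
\theta_\Phi\,|\det|^{s-1/2}\,dg .$$
Call a cusp form \emph{pure} if its Whittaker function is a product
$\prod W_v$, where $W_v$ is spherical and $W_v(1)=1$ for $v\notin S$. We use
the following results from \cite{JS1,JS2}; see also \cite{Cog}. Part (iii) is
due to Bernstein \cite{Ber} and Baruch \cite{Bar}.

\begin{theorem}[Rankin--Selberg theory]\label{RS}
Let $\varphi\in\pi$ and $\varphi'\in\sigma$ be pure. Let $\Phi=\prod\Phi_v$,
with $\Phi_v=1_{\cO_v^n}$ outside $S$.
\begin{enumerate}
\item[(i)] For $\re s>1$ the integral $I$ converges absolutely, and
$$I(s,\varphi,\varphi',\Phi)=L^S(s,\pi\times\tilde\sigma)
\prod_{v\in S}Z_v(s,W_v,W'_v,\Phi_v).$$
\item[(ii)] Each $Z_v$ converges for $\re s\geq1$ and continues
meromorphically. For some choice of data it is not identically zero.
\item[(iii)] $\|\cdot\|$ is a $G_v$-invariant norm on the Whittaker model.
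Hence $Z_v(1,W,W,\Phi_v)=\|W\|^2\int\Phi_v$.
\item[(iv)] The square of the Petersson norm of $\varphi$ equals
$\operatorname{Res}_{s=1}L^S(s,\pi\times\tilde\pi)\prod_{v\in S}\|W_v\|^2$,
up to a positive factor that depends only on the measures.
\item[(v)] $L(s,\pi\times\tilde\sigma)$ is holomorphic for $0<\re s<1$. Its
factor at a finite place $v$ is a product of at most $n^2$ terms
$(1-zq_v^{-s})^{-1}$, $z\in\mathbb C$.
\end{enumerate}
The same statements hold with $\bar\psi$ in place of $\psi$.
\end{theorem}

For fixed real $s>1$, Li \cite{Li} proved that
$L(s,\pi\times\tilde\pi)\ll C(\pi)^\eps$, where $C(\pi)$ is the analytic
conductor. For number fields see also \cite[\S3]{HT}. A cuspidal
representation of level $\fq$ has conductor dividing $\fq^n$ (see \cite{MY}),
and the Euler factors of $L(s,\pi\times\tilde\pi)$ are at least $1$ for $s>1$.
This gives the following bound.

\begin{theorem}[Li]\label{LiBound}
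For $s\geq1+\eps$ we have $L^S(s,\pi\times\tilde\pi)\lle1$ and
$L^S(s,\sigma\times\tilde\sigma)\lle1$.
\end{theorem}

We also use the standard bound for Kloosterman sums. We need it only for
$i\leq2$. The case $i=1$ is Weil's theorem, and the case $i=2$ follows by
stationary phase (cf.\ \cite[Chapters 11 and 12]{IK}).

\begin{theorem}[Kloosterman sums]\label{Kl}
Let $x,y\in F_v$, and let $i\geq0$ be minimal with
$x,y\in\fp_v^{-i}\fd^{-1}\cO_v$. Then, for the probability Haar measure,
$\int_{\cO_v^\times}\psi_v(ux+u^{-1}y)\,du\ll_F q_v^{-i/2}$.
\end{theorem}

Finally, we recall some geometry of numbers (see \cite[Chapter VIII]{Cas}).

\begin{theorem}[Minkowski, Mahler]\label{Mink}
Let $\cL\subset\mathbb R^d$ be a lattice with successive minima
$\lambda_1\leq\dots\leq\lambda_d$ and dual lattice $\cL^*$. With constants
depending only on $d$,
$$\prod_i\lambda_i\asymp\operatorname{covol}\cL,\qquad
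\#\{x\in\cL:|x|\leq\rho\}\ll\prod_i\max(1,\rho/\lambda_i),\qquad
\lambda_d(\cL)\lambda_1(\cL^*)\leq C_d .$$
\end{theorem}

\section{Reformulation in terms of a period}\label{Reform}
In this section we choose vectors and reduce Theorem \ref{Main} to a bound for
their period. The choice at the ramified places is given by the next theorem,
which is proved in Section \ref{Local}.

\begin{theorem}[Test vectors]\label{Test}
Let $v\mid\fq$, and omit the index $v$ from $\fp,q,r,\nu,k,Q$. There exist
$K(\fp^r)$-fixed Whittaker functions $W_v$ of $\pi_v$ and $W'_v$ of
$\sigma_v$, both of norm $1$, and a Schwartz function $\Phi_v$ of $L^2$-norm
$1$, with the following properties.
\begin{enumerate}
\item[(i)] $\Phi_v$ is supported in $e+\fp^\nu\cO_v^n$ and is invariant under
translations by $\fp^r\cO_v^n$.
\item[(ii)] $|Z_v(s,W_v,W'_v,\Phi_v)|=
q^{kn/4}\,Q^{-n^2/4+(\re s-1/2)n(n-1)/2}$.
\item[(iii)] There are finitely many $c_i>0$ and lattices
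$\Lambda_i,\Lambda'_i$, lying between $\fp^r\cO_v^n$ and
$\fp^{-r}\fd^{-1}\cO_v^n$, such that
$$\Big|\int_{\cO_v^\times}A_{\Phi_v,\Phi_v}(ua,u^{-1}b)\,du\Big|\leq
\sum_ic_i\,1_{\Lambda_i}(a)\,1_{\Lambda'_i}(b).$$
Here $du$ has total mass $1$, and the numbers
$w_i:=\vol\Lambda_i\cdot\vol\Lambda'_i$ satisfy
\begin{align*}
\textstyle\sum c_iw_i&\ll q^{-r/4},&\textstyle\sum c_iw_i^{1/2}&\ll q^{-r/4}
&&\text{if }k=0,\\
\textstyle\sum c_iw_i&\ll1,&\textstyle\sum c_iw_i^{1/2}&\ll k\,q^{k(n/2-1)}
&&\text{if }k>0.
\end{align*}
\end{enumerate}
\end{theorem}

\begin{notation}
Let $\omega:=\omega_\pi\bar\omega_\sigma$ be the quotient of the central
characters. At the infinite places fix $W_v,W'_v,\Phi^0_v$, depending only on
$\pi_v$ and $\sigma_v$, whose zeta integral is not identically zero. Put
$\Phi^0:=\prod_{v\mid\infty}\Phi^0_v$ and
$\Phi_\infty(x):=\Phi^0(x)-2^d\Phi^0(2x)$. Then $\int\Phi_\infty=0$, and the
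corresponding archimedean integral
$$Z_\infty(s):=\big(1-\omega_\infty(2)^{-1}2^{d(1-s)}\big)
\prod_{v\mid\infty}Z_v(s,W_v,W'_v,\Phi_v^0)$$
is a non-zero meromorphic function. At $v\mid\fq$ take the data of Theorem
\ref{Test}, and outside $S$ take $\Phi_v=1_{\cO_v^n}$. This defines pure cusp
forms $\varphi,\varphi'$ and a Schwartz function $\Phi$ with
$\Phi(0)=\widehat\Phi(0)=0$. We abbreviate $I(s,\varphi,\varphi',\cdot)$ to
$I(s,\cdot)$.
\end{notation}

\begin{theorem}\label{Period}
For $|s-\frac12|\leq\eps$, the continuation of $I(s,\Phi)$ satisfies
$$I(s,\Phi)\lle T_0^{-\frac1{8(n+1)}}\,T_1^{\frac n4-\frac12}.$$
\end{theorem}

\begin{proposition}\label{Reduction}
Theorem \ref{Main} follows from Theorem \ref{Period}.
\end{proposition}
\begin{proof}
Write $L(s):=L(s,\pi\times\tilde\sigma)$, and let $L_v(s)$ be its Euler
factors. By Theorem \ref{RS}(i),
$$L(s)=I(s,\Phi)\,Z_\infty(s)^{-1}\prod_{v\mid\fq}Z_v(s)^{-1}
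\prod_{v\mid\fq}L_v(s).$$
Since $\log|L|$ is subharmonic, $\log|L(\frac12)|$ is at most the mean of
$\log|L|$ over the disc $|s-\frac12|\leq\eps$. On this disc,
$\prod_{v\mid\fq}Z_v(s)^{-1}\lle T^{n^2/4}T_1^{-n/4}$ by Theorem
\ref{Test}(ii). The mean of $\log|Z_\infty|$ is a finite constant.

It remains to treat the last product. We have
$|1-\rho\exp(i\vartheta)|\geq|\sin\vartheta|$ for $\rho\geq0$, and
$\int_{-1}^1\log|\sin(\vartheta-t\log q)|^{-1}dt$ is bounded uniformly for
real $\vartheta$ and $q\geq2$. By Theorem \ref{RS}(v), the mean of
$\log|L_v|$ is therefore bounded above in terms of $n$ and $\eps$. So the last
product contributes a factor $\prod_{v\mid\fq}C\lle1$. Multiplying these
bounds and rescaling $\eps$ gives Theorem \ref{Main}.
\end{proof}

\section{Proof of the main theorem}
By Proposition \ref{Reduction}, it suffices to prove Theorem \ref{Period}. We
first count short vectors on average.

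\begin{definition}
A Schwartz function $h=\prod h_v$ on $\A_f^n$, with $h_v\geq0$, is
\emph{admissible} if the following conditions hold.
\begin{itemize}
\item For $v\mid\fq$, the function $h_v$ is supported in
$\fp_v^{-r_v}\fd^{-1}\cO_v^n$.
\item For $v\nmid\fq$ we have $h_v=1_{\fa\cO_v^n}$, where $\fa$ is a
fractional ideal prime to $\fq$ with $T^{-1}\leq\Nm\fa\leq T$.
\end{itemize}
An open compact submodule $\Lambda\subset\A_f^n$ is admissible if $1_\Lambda$
and $1_{\Lambda^\perp}$ are.
\end{definition}

\begin{notation}
Let $f(x):=(1+|x|)^{-3d}$ on $F_\infty^n$. For $\rho>0$ put
$$\Theta_\rho(g,h):=\sum_{\xi\neq0,\ |\xi g_\infty|\leq\rho}h(\xi g_f),\qquad
E(g,h):=\sum_{\xi\neq0}f(\xi g_\infty)h(\xi g_f),$$
where $\xi$ runs over $F^n$. We write $\Lambda$ in place of $h=1_\Lambda$.
Note that
\begin{equation}\label{Dyadic}
E(g,h)\ll\sum_{j\geq0}2^{-3dj}\,\Theta_{2^j}(g,h).
\end{equation}
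Let $X_Y:=\{g\in[G]:Y\leq|\det g|\leq2Y\}$. We always assume that
$T^{-O(1)}\leq Y\leq T^{O(1)}$. The involution $\iota$ preserves the measure
and maps $X_Y$ to $X_{1/(2Y)}$. The symbol $\varphi_0$ stands for any of the
four forms $\varphi,\varphi',\varphi^\iota,\varphi'^\iota$.
\end{notation}

\begin{lemma}\label{First}
Let $h$ be admissible, $\rho>0$ and $s\in\{1+\eps,2\}$. Then
$$\int_{[G]}|\varphi_0(g)|^2\,\Theta_\rho(g,h)\,|\det g|^s\,dg\lle
T^{O(s-1)}\rho^{ds}\int h .$$
\end{lemma}
\begin{proof}
The function $|\varphi_0|$ is invariant under the center. Translating by a
central idele shows that the integral is $\rho^{ds}\Nm\fa^{-ns}$ times its
value for $\rho=1$ and $\fa=\cO$. At the same time $\int h$ is multiplied by
$\Nm\fa^{-n}$. So we may assume that $\rho=1$ and $\fa=\cO$.

Majorize the indicator of the unit ball by a multiple of a Gaussian and apply
Theorem \ref{RS}(i) to the pair $\varphi_0,\varphi_0$. The $L$-function is
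$\lle1$ by Theorem \ref{LiBound}, and the archimedean integrals are constants.

Let $v\mid\fq$, and let $W_{0,v}$ be the local Whittaker function of
$\varphi_0$. It is fixed by $K(\fp_v^{r_v})$. Let
$g\in U_v\operatorname{diag}(a_1,\dots,a_n)G(\cO_v)$. If $W_{0,v}(g)\neq0$
then $|a_i/a_{i+1}|\leq Q_v$, and if $h_v(eg)\neq0$ then $|a_n|\leq Q_v$.
Hence $|\det g|\leq Q_v^{n(n+1)/2}$ on the support of the local integrand. By
Theorem \ref{RS}(iii),
$$Z_v(s,W_{0,v},W_{0,v},h_v)\leq Q_v^{(s-1)n(n+1)/2}\,\|W_{0,v}\|^2\int h_v .$$

It remains to check that $\prod_{v\mid\fq}\|W_{0,v}\|\ll1$. For $\varphi$ and
$\varphi'$ this product is $1$. The form $\varphi^\iota\in\tilde\pi$ is pure,
with $\bar\psi$-Whittaker function $\prod W_v(w_0g_v^\iota)$, where $w_0$ is
the antidiagonal permutation matrix. It has the same Petersson norm as
$\varphi$. By Theorem \ref{RS}(iv), the products of the local norms over $S$
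agree for $\varphi$ and $\varphi^\iota$. The archimedean norms are fixed, so
the claim follows. The same argument applies to $\varphi'^\iota$.
\end{proof}

\begin{corollary}
For admissible $h$ we have
\begin{gather}
\int_{X_Y}|\varphi_0|^2\,\Theta_\rho(g,h)\lle\rho^{d(1+\eps)}\,Y^{-1}\!\int h,
\qquad\int_{X_Y}|\varphi_0|^2E(g,h)\lle Y^{-1}\!\int h,\label{Mean}\\
\int_{[G]}|\varphi_0|^2E(g,h)\,|\det g|^2\ll T^{O(1)}\!\int h,\label{Tail}\\
\int_{X_Y}|\varphi_0|^2\lle1.\label{Mass}
\end{gather}
\end{corollary}
\begin{proof}
The bounds \eqref{Mean} and \eqref{Tail} follow from the lemma and
\eqref{Dyadic}. The left side of \eqref{Mass} does not depend on $Y$, by
central translation. By Minkowski's theorem there is $\rho\ll1$ such that
$\Theta_\rho(g,\widehat\cO^n)\geq1$ on $X_1$. So \eqref{Mass} follows from
\eqref{Mean}.
\end{proof}

We need a similar estimate for pairs of vectors. We state it now and prove it
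in Section \ref{PfKey}.

\begin{lemma}[Key lemma]\label{Key}
Let $\Lambda,\Lambda'$ be admissible and put $w:=\vol\Lambda\cdot\vol\Lambda'$.
Then
$$\int_{X_Y}|\varphi'(g)|^2\,E(g,\Lambda)\,E(g^\iota,\Lambda')\,dg\lle
w+w^{1/2}.$$
\end{lemma}

Pairs of vectors enter through the following identity.

\begin{lemma}\label{Poisson}
Let $\Psi$ be a Schwartz function on $\A^n$ with $\Psi(0)=\widehat\Psi(0)=0$.
Then $\theta_\Psi(g)=\theta_{\widehat\Psi}(g^\iota)$, and
\begin{multline*}
|\theta_\Psi(g)|^2=|\det g|\sum_{\xi\neq0}|\Psi(\xi g)|^2
+|\det g|^{-1}\sum_{\eta\neq0}|\widehat\Psi(\eta g^\iota)|^2\\
-\|\Psi\|_2^2+\sum_{\xi\neq0}\sum_{\eta\neq0}A_{\Psi,\Psi}(\xi g,\eta g^\iota).
\end{multline*}
\end{lemma}
\begin{proof}
The first statement is Poisson summation. For the second, write
$$|\theta_\Psi(g)|^2=|\det g|\sum_{\xi,\xi'\in F^n}
\Psi(\xi'g+\xi g)\overline{\Psi(\xi'g)}
=\sum_{\xi,\eta\in F^n}A_{\Psi,\Psi}(\xi g,\eta g^\iota),$$
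by Poisson summation in $\xi'$. The terms with $\xi=0$ give the first sum in
the lemma. The Fourier transform of $a\mapsto A_{\Psi,\Psi}(a,0)$ is
$|\widehat\Psi|^2$, so the terms with $\eta=0$ give the second sum. The term
$A_{\Psi,\Psi}(0,0)=\|\Psi\|_2^2$ has been counted twice.
\end{proof}

\begin{notation}[The amplifier]
Fix $s$ with $|s-\frac12|\leq\eps$, and let
$M:=T^\eps T_0^{1/(4(n+1))}$. Let $\cP$ be the set of prime ideals
$\fl\nmid\fq$ with $M\leq\Nm\fl\leq2M$. Since $T$ is large,
$|\cP|\gg M/\log M$ and $4M^2\leq T$. Let $z_\fl$ be a uniformizer at $\fl$,
viewed as an idele. Put
$$\Phi_\fl(x):=|z_\fl|^{-n/2}\Phi(x/z_\fl),\qquad
\Psi:=\frac1{|\cP|}\sum_{\fl\in\cP}
\omega(z_\fl)^{-1}|z_\fl|^{-n(s-1/2)}\,\Phi_\fl .$$
\end{notation}

A central translation gives
$I(s,\Phi_\fl)=\omega(z_\fl)|z_\fl|^{n(s-1/2)}I(s,\Phi)$. Hence
$I(s,\Psi)=I(s,\Phi)$. The coefficient of each $\Phi_\fl$ in $\Psi$ is
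$\lle|\cP|^{-1}$, and $\Psi(0)=\widehat\Psi(0)=0$.

\begin{proposition}\label{Second}
$\displaystyle\int_{X_Y}|\varphi'|^2|\theta_\Psi|^2\lle
T_0^{-\frac1{4(n+1)}}\,T_1^{\frac n2-1}$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{Poisson} and discard the negative term $-\|\Psi\|_2^2$.
Expand the three remaining terms as averages over $(\fl,\fl')\in\cP^2$.

Consider the first two terms. By Theorem \ref{Test}(i), the finite parts of
$|\Phi_\fl\Phi_{\fl'}|$ and $|\widehat\Phi_\fl\widehat\Phi_{\fl'}|$ are
multiples of admissible functions. Their integrals are $1$ if $\fl=\fl'$, and
$\Nm(\fl\fl')^{-n/2}$ otherwise. The archimedean parts are $\ll f$. By
\eqref{Mean} for $\varphi'$ and $\varphi'^\iota$, these two terms contribute
$\lle M^{-1}+M^{-n}\ll M^{-1}$.

In the last term, substitute $g\mapsto ug$ for a scalar
$u\in\prod_{v\mid\fq}\cO_v^\times$. This preserves $X_Y$ and $|\varphi'|$.
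So we may replace $A_{\Phi_\fl,\Phi_{\fl'}}(a,b)$ by the average over $u$ of
$A_{\Phi_\fl,\Phi_{\fl'}}(ua,u^{-1}b)$. This average is a product of local
factors, with the following absolute values.
\begin{itemize}
\item At infinity it is $\ll f(a)f(b)$, since $A_{\Phi_\infty,\Phi_\infty}$ is
a Schwartz function.
\item At $v\mid\fq$ it is bounded by Theorem \ref{Test}(iii).
\item If $\fl\neq\fl'$, then at $v\in\{\fl,\fl'\}$ it is
$q_v^{-n/2}\,1_{\cO_v^n}(a)\,1_{\fp_v^{-1}\cO_v^n}(b)$.
\item If $\fl=\fl'$, then at $v=\fl$ it is
$1_{\fp_v\cO_v^n}(a)\,1_{\fp_v^{-1}\cO_v^n}(b)$.
\item At the other places it is $1_{\cO_v^n}(a)\,1_{\cO_v^n}(b)$.
\end{itemize}
Put $\beta:=\Nm(\fl\fl')^n$ if $\fl\neq\fl'$, and $\beta:=1$ otherwise.
Multiplying the local bounds, we see that the average is
$$\ll\beta^{-1/2}f(a_\infty)f(b_\infty)\sum_ic_i\,
1_{\Lambda_i}(a_f)\,1_{\Lambda'_i}(b_f).$$
Here $\Lambda_i,\Lambda'_i$ are admissible,
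$\vol\Lambda_i\cdot\vol\Lambda'_i=\beta w_i$, and $c_i,w_i$ are products over
$v\mid\fq$ of the local quantities. Thus
$$\sum c_iw_i\lle T_0^{-1/4},\qquad
\sum c_iw_i^{1/2}\lle T_0^{-1/4}T_1^{n/2-1}.$$
By the key lemma, each pair $(\fl,\fl')$ contributes
$$\lle\beta^{-1/2}\sum_ic_i\big(\beta w_i+(\beta w_i)^{1/2}\big)
\lle M^nT_0^{-1/4}+T_0^{-1/4}T_1^{n/2-1}.$$
Both $M^{-1}$ and $M^nT_0^{-1/4}$ are $\lle T_0^{-1/(4(n+1))}$. Since
$n\geq2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Period}]
Each of $|\Phi_\fl|$ and $|\widehat\Phi_\fl|$ is
$\ll T^{O(1)}f\otimes h$ for an admissible $h$ with $\int h\ll T^{O(1)}$. In
the region $|\det g|\geq1$ we use
$2|\varphi\varphi'|\leq|\varphi|^2+|\varphi'|^2$ and \eqref{Tail}. In the
region $|\det g|\leq1$ we do the same after writing
$\theta_\Psi(g)=\theta_{\widehat\Psi}(g^\iota)$ and applying $\iota$. This
shows that the integral defining $I(s',\Psi)$ converges absolutely for
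$-1\leq\re s'\leq2$, and hence represents its continuation there. It also
shows that at $s'=s$ the region $|\det g|\notin[T^{-C},T^C]$ contributes
$\ll T^{O(1)-C}$. Choose $C$, depending only on $F$ and $n$, so that this is
$\ll T^{-1}$.

The remaining region is covered by $\ll\log T$ sets $X_Y$, and
$|\det g|^{s-1/2}\lle1$ on each of them. By the Cauchy--Schwarz inequality,
\eqref{Mass} and Proposition \ref{Second},
\[
\int_{X_Y}|\varphi\,\varphi'\,\theta_\Psi|\leq
\Big(\int_{X_Y}|\varphi|^2\Big)^{1/2}
\Big(\int_{X_Y}|\varphi'\theta_\Psi|^2\Big)^{1/2}
\lle T_0^{-\frac1{8(n+1)}}\,T_1^{\frac n4-\frac12}.\qedhere
\]
\end{proof}

\begin{remark}\label{Maass}
The archimedean data affect the constants only through $\Phi_\infty$, through
a lower bound for the mean of $\log|Z_\infty|$ in Proposition \ref{Reduction},
and through the archimedean integrals and norms in Lemma \ref{First}. Suppose
that $F=\Q$ and that $\pi_\infty,\sigma_\infty$ are spherical. Take the
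normalized spherical Whittaker functions, and let $\Phi^0$ be the standard
Gaussian. By Stade's formula \cite{Sta}, the zeta integrals of these data are
the archimedean Rankin--Selberg $L$-factors, up to a constant. When the
spectral parameters are bounded, the factor of
$\pi_\infty\times\tilde\sigma_\infty$ is bounded below near $\frac12$. The
factors of $\pi_\infty\times\tilde\pi_\infty$ and
$\sigma_\infty\times\tilde\sigma_\infty$ are bounded above at $1+\eps$ and at
$2$. Also, $\iota$ preserves the archimedean norms. Hence Theorem \ref{Main}
is uniform in such families.
\end{remark}

\section{Proof of the key lemma}\label{PfKey}
We deduce the key lemma from the following bound for the variance.

\begin{proposition}\label{Var}
Let $\Lambda$ be admissible and $\kappa:=Y^{-1}\vol\Lambda$. There is a
constant $C$, depending only on $d$, such that
$R(g):=\max(0,E(g,\Lambda)-C\kappa)$ satisfies
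$\int_{X_Y}|\varphi_0|^2R^2\lle\kappa$.
\end{proposition}

\begin{proof}[Proof of the key lemma]
Let $\mu$ be the measure $|\varphi'|^2dg$ on $X_Y$. Put $E:=E(g,\Lambda)$,
$E':=E(g^\iota,\Lambda')$ and $\kappa':=2Y\vol\Lambda'$, so that
$\kappa\kappa'=2w$. Apply Proposition \ref{Var} to $\varphi'$ on $X_Y$ and to
$\varphi'^\iota$ on $X_{1/(2Y)}$. We obtain $E\leq C\kappa+R$ and
$E'\leq C\kappa'+R'$, where $0\leq R\leq E$, $\int R^2d\mu\lle\kappa$ and
$\int R'^2d\mu\lle\kappa'$. Therefore
$$EE'\leq C\kappa E'+RE'\leq C\kappa E'+C\kappa'E+RR'.$$
By \eqref{Mean}, the integrals of the first two terms are $\lle\kappa\kappa'$.
By the Cauchy--Schwarz inequality, the integral of the third is
$\lle(\kappa\kappa')^{1/2}$.
\end{proof}

\subsection{A lemma on lattices}
\begin{notation}
For a lattice $\cL\subset\mathbb R^d$, put
$D_\rho(\cL):=(\rho/\lambda_1(\cL))^{d/2}$ if $\lambda_1(\cL)\leq\rho$, and
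$D_\rho(\cL):=0$ otherwise.
\end{notation}

\begin{lemma}\label{Count}
If $\operatorname{covol}\cL\asymp\kappa^{-1}$, then
$$\#\{x\in\cL\setminus0:|x|\leq\rho\}\ll
\rho^d\kappa+D_\rho(\cL)+\rho^d\kappa\,D_{C_d/\rho}(\cL^*).$$
\end{lemma}
\begin{proof}
We may assume that $\lambda_1\leq\rho$. Let $m$ be maximal with
$\lambda_m\leq\rho$. By Theorem \ref{Mink}, the left side is
$$\ll\prod_{i\leq m}\frac\rho{\lambda_i}\asymp
\rho^d\kappa\prod_{i>m}\frac{\lambda_i}\rho .$$
If $m\leq d/2$, the first product is at most $D_\rho(\cL)$. If $m=d$, the
second product is empty. If $d/2<m<d$, then
$1<\lambda_d/\rho\leq C_d/(\rho\lambda_1(\cL^*))$. In this case the second
product is at most $(\lambda_d/\rho)^{d/2}\leq D_{C_d/\rho}(\cL^*)$.
\end{proof}

\subsection{Proof of Proposition \ref{Var}}
For $g\in X_Y$ consider the lattice
$$\cL=\cL(g,\Lambda):=\{\xi g_\infty:\xi\in F^n,\ \xi g_f\in\Lambda\}
\subset F_\infty^n .$$
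Its covolume is $|\det g|/\vol\Lambda\asymp\kappa^{-1}$, and
$\Theta_\rho(g,\Lambda)$ counts its non-zero vectors of length at most $\rho$.
Its dual for the trace pairing is $\cL(g^\iota,\Lambda^\perp)$, which is
isometric to the Euclidean dual $\cL^*$.

Let $\|\cdot\|$ be the $L^2$-norm on $X_Y$ for the measure $|\varphi_0|^2dg$.
We have
$D_\rho(\cL)^2\leq\sum_{j\geq0}2^{(j+1)d}\,\Theta_{2^{-j}\rho}(g,\Lambda)$.
By \eqref{Mean}, for every $\rho>0$,
$$\|D_\rho(\cL)\|^2\lle\sum_{j\geq0}2^{jd}(2^{-j}\rho)^{d(1+\eps)}\kappa
\ll\rho^{d(1+\eps)}\kappa .$$
The same argument for $\varphi_0^\iota$ and $\Lambda^\perp$ gives
$\|D_\rho(\cL^*)\|^2\lle\rho^{d(1+\eps)}\kappa^{-1}$. Hence, for $\rho\geq1$,
$$\big\|D_\rho(\cL)+\rho^d\kappa\,D_{C_d/\rho}(\cL^*)\big\|\lle
\rho^d\kappa^{1/2}.$$
Insert Lemma \ref{Count} with $\rho=2^j$ into \eqref{Dyadic} and sum over $j$.
This bounds $E(g,\Lambda)$ by $C\kappa$ plus a function of norm
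$\lle\kappa^{1/2}$. \qed

\section{Test vectors and proof of Theorem \ref{Test}}\label{Local}
This section is local, and we omit the index $v$ throughout. Put
$K_j:=1+\fp^jM_n(\cO)$. The only properties of $\nu$ used in the construction
are
$$1\leq\nu,\qquad2\nu\leq r\leq3\nu .$$

\begin{notation}
Let $c$ generate $\fp^r\fd$ and put $\psi_c(x):=\psi(x/c)$. Then $\fp^r$ is
the largest ideal on which $\psi_c$ is trivial. We view $\psi_c$ as a
character of $U$, and realize $\pi$ and $\sigma$ in their $\psi_c$-Whittaker
models. For $\tau\in M_n(\cO)$ put
$$\chi_\tau(1+y):=\psi_c(\tr\tau y),\qquad y\in\fp^{r-\nu}M_n(\cO).$$
These are all the characters of the abelian group $K_{r-\nu}/K_r$, and
$\chi_\tau$ depends only on $\tau$ modulo $\fp^\nu$. They are invariant under
conjugation by $K_\nu$.

Let $e_1,\dots,e_n$ be the standard column vectors. We call $\tau$ a
\emph{companion matrix} if $\tau e_i=e_{i+1}$ for $i<n$.
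\end{notation}

\subsection{The Whittaker functions}
\begin{lemma}\label{Companion}
There is a companion matrix $\tau\in M_n(\cO)$ such that the
$\chi_\tau$-eigenspace $\cH_\pi$ of $K_{r-\nu}$ in $\pi$ is non-zero.
\end{lemma}
\begin{proof}
Let $W\neq0$ be fixed by $K_r$. After a translation by $G(\cO)$, we may assume
that $W(a)\neq0$ for some diagonal $a$. Invariance under $U\cap K_r$ forces
$a_i/a_{i+1}\in\cO$. Every element of $K_r$ is a product $ub$, with
$u\in U\cap K_r$ and $b\in K_r$ lower triangular. We have $\psi_c(u)=1$ and
$a^{-1}ba\in K_r$, so $W(uba)=W(a)$. Thus the $K_r$-fixed vector
$W_1(g):=\int_{K_r}W(gha)\,dh$ satisfies $W_1(1)\neq0$.

Some eigencomponent $W_2$ of $W_1$ under $K_{r-\nu}$ also satisfies
$W_2(1)\neq0$. Its character $\chi_{\tau_0}$ must then agree with $\psi_c$ on
$U\cap K_{r-\nu}$. So we can choose $\tau_0$ with ones on the subdiagonal and
zeros below it. The matrix $u$ with columns
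$e_1,\tau_0e_1,\dots,\tau_0^{n-1}e_1$ lies in $U(\cO)$, and
$\tau:=u^{-1}\tau_0u$ is a companion matrix. The vector $\pi(u^{-1})W_2$
transforms by $\chi_\tau$.
\end{proof}

Fix such a $\tau$. Define $\cH_\sigma\neq0$ in the same way, using a possibly
different companion matrix. Both spaces are finite dimensional and
$K_\nu$-stable. We will compare their restrictions to $P$.

\begin{lemma}\label{Support}
Let $0<j<r$. Let $V'$ be a space of functions $W$ on $P$ with
$W(up)=\psi_c(u)W(p)$ for $u\in U$. Suppose that $V'$ is stable under right
translations by $P\cap K_j$, and that $U\cap K_{r-j}$ acts on it by $\psi_c$.
Then every element of $V'$ is supported in $U(P\cap K_j)$.
\end{lemma}
\begin{proof}
Embed $\GL_i$ in the upper left corner of $G$, and let $P_i$ be its mirabolic
subgroup. We prove the claim for $p\in P_i$ by induction on $i$, for all
$W\in V'$ at once. The group $P_1$ is trivial.

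Let $i\geq2$, $p\in P_i$ and $W(p)\neq0$. Modulo $U$, we may assume that
$p\in\GL_{i-1}$. Let $y\in F^{i-1}$ be its last row. Translate $W$ by the
unipotent element whose $i$-th column above the diagonal is
$x\in\fp^{r-j}\cO^{i-1}$. This gives $\psi_c(y\cdot x)=\psi_c(x_{i-1})$ for
all such $x$. Hence $y\equiv(0,\dots,0,1)$ modulo $\fp^j$. So $p=p'h$, with
$p'\in P_{i-1}$ and $h\in\GL_{i-1}\cap K_j$. Now apply the induction
hypothesis to $p'$ and the translate of $W$ by $h$.
\end{proof}

\begin{notation}
Put $J:=P\cap K_\nu$ and $J_0:=P\cap K_{r-\nu}$. All companion matrices define
the same character $\chi(1+y)=\psi_c(\sum_iy_{i,i+1})$ of $J_0$. Let $V$ be
the space of functions on $P$ such that $W(uph)=\psi_c(u)\chi(h)W(p)$ for
$u\in U$ and $h\in J_0$. It is stable under right translations by $J$.
\end{notation}

\begin{lemma}\label{Irred}
The representation $V$ of $J$ is irreducible. Restriction to $P$ gives
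$J$-equivariant isomorphisms $\cH_\pi\to V$ and $\cH_\sigma\to V$.
\end{lemma}
\begin{proof}
By Lemma \ref{Support} with $j=\nu$, the elements of $V$ are supported in
$UJ$. In particular $V$ is finite dimensional. Let $V_0\subset V$ be the
$\psi_c$-eigenspace of $U\cap K_\nu$. By Lemma \ref{Support} with $j=r-\nu$,
its elements are supported in $UJ_0$. Hence $\dim V_0\leq1$.

Every non-zero subrepresentation of $V$ contains a function $W$ with
$W(1)\neq0$. Averaging it over $U\cap K_\nu$ against $\bar\psi_c$ does not
change the value at $1$. So every non-zero subrepresentation contains the line
$V_0$. Since $V$ is semisimple, it is irreducible. The two restriction maps
are injective by Theorem \ref{RS}(iii), and their sources are non-zero. Hence
they are isomorphisms.
\end{proof}

\begin{notation}
Let $\mathcal R:=\cO[\tau]$ and $H:=1+\fp^\nu\mathcal R$. Then $H$ is an
abelian subgroup of $K_\nu$. For $0\leq j<n$, the first non-zero entry of the
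row $e\tau^j$ is a $1$ in position $n-j$. Therefore $y\mapsto ey$ is an
isomorphism of $\cO$-modules $\mathcal R\to\cO^n$. We use it to identify
$\mathcal R$ with $\cO^n$, and $H$ with $e+\fp^\nu\cO^n$.
\end{notation}

\begin{lemma}\label{Scalar}
The group $H$ acts on $\cH_\pi$ by a character.
\end{lemma}
\begin{proof}
Let $1+x\in H$ and $1+y\in K_\nu$. Their commutator lies in
$K_{2\nu}\subset K_{r-\nu}$ and is congruent to $1+xy-yx$ modulo
$\fp^{3\nu}$. Since $x$ commutes with $\tau$, we have $\tr\tau(xy-yx)=0$. As
$3\nu\geq r$, the commutator acts trivially on $\cH_\pi$. So the action of $H$
commutes with that of $J$. The claim follows from Lemma \ref{Irred} and
Schur's lemma.
\end{proof}

\subsection{Proof of parts (i) and (ii)}
Since $H$ is abelian, it has an eigenvector $W'\in\cH_\sigma$. By Lemma
\ref{Irred}, there is $W\in\cH_\pi$ with $W|_P=W'|_P$. By Lemma \ref{Scalar},
$W$ is an eigenvector of $H$ as well. Thus there is a character $\alpha$ of
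$H$, trivial on $1+\fp^r\mathcal R$, such that
\begin{equation}\label{Coherent}
W(ph)\overline{W'(ph)}=\alpha(h)\,|W(p)|^2\qquad(p\in P,\ h\in H).
\end{equation}
Put $t:=\operatorname{diag}(c^{1-n},\dots,c^{-1},1)\in P$ and define
$$W_v(g):=W(t^{-1}g),\qquad W'_v(g):=W'(t^{-1}g),\qquad
\Phi:=\vol(\fp^\nu\cO^n)^{-1/2}\,\bar\alpha\,1_H .$$
Then $W_v$ and $W'_v$ are $K_r$-fixed $\psi$-Whittaker functions. They agree
on $P$, so after a common rescaling both have norm $1$. The function $\Phi$
has norm $1$ and satisfies (i).

In \eqref{Zdef}, for $x$ in the support of $\Phi$, choose $g_x\in H$. The
restriction of $W_v$ to $P$ is supported in $tUJ$, where
$|\det|=Q^{n(n-1)/2}$. By \eqref{Coherent},
$$Z(s,W_v,W'_v,\Phi)=Q^{(s-1)n(n-1)/2}\,\vol(\fp^\nu\cO^n)^{1/2}.$$
Finally, $\vol(\fp^\nu)=q^{-\nu}\Nm\fd^{-1/2}=q^{k/2}Q^{-1/2}$. This gives
(ii). \qed

\subsection{Proof of part (iii)}
We first compute $A:=A_{\Phi,\Phi}$. The map $y\mapsto\alpha(1+y)$ is an
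additive character of $\fp^{r-\nu}\mathcal R/\fp^r\mathcal R$. So it equals
$\psi(\ell(y))$ for an $\cO$-linear form $\ell:\mathcal R\to c^{-1}\cO$.
Define a linear map $B:\cO^n\to c^{-1}\cO^n$ by $y\cdot Ba=\ell(ay)$, where
$ay$ is the product in $\mathcal R$. Put
$$\Gamma:=\fp^\nu\cO^n,\qquad\Gamma^\perp=\fp^{-\nu}\fd^{-1}\cO^n .$$
For $a,y\in\fp^\nu\mathcal R$ we have
$$\frac{1+y+a}{1+y}=(1+a)\Big(1-\frac{ay}{(1+y)(1+a)}\Big).$$
The last factor is congruent to $1-ay$ modulo $\fp^r\mathcal R$, and
$ay\in\fp^{r-\nu}\mathcal R$. Hence
$\bar\alpha(1+y+a)\,\alpha(1+y)=\bar\alpha(1+a)\,\psi(y\cdot Ba)$. Integrating
over $y$, we obtain
\begin{equation}\label{Amb}
A(a,b)=\begin{cases}\bar\alpha(1+a)\,\psi(b_n)&
\text{if }a\in\Gamma\text{ and }b+Ba\in\Gamma^\perp,\\
0&\text{otherwise.}\end{cases}
\end{equation}
Write $A^\natural(a,b):=\int_{\cO^\times}A(ua,u^{-1}b)\,du$.

\medskip\noindent\emph{Case $k=0$.} Here $\nu=r/2\in\{1,2\}$. We have
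$B\Gamma\subset\Gamma^\perp$, and $\alpha(1+a)=\psi(\ell(a))$ for
$a\in\Gamma$. So \eqref{Amb} gives
$$A^\natural(a,b)=1_\Gamma(a)\,1_{\Gamma^\perp}(b)
\int_{\cO^\times}\psi\big(-u\,\ell(a)+u^{-1}b_n\big)\,du .$$
For $0\leq j\leq\nu$ put
$\Lambda'_j:=\{b\in\Gamma^\perp:b_n\in\fp^{j-\nu}\fd^{-1}\}$. By Theorem
\ref{Kl},
$$A^\natural(a,b)\ll\sum_{j=0}^\nu q^{(j-\nu)/2}\,1_\Gamma(a)\,
1_{\Lambda'_j}(b).$$
Here $w_j=q^{-j}$. Hence both sums in (iii) are $\ll q^{-\nu/2}=q^{-r/4}$.

\medskip\noindent\emph{Case $k>0$.} Write $[b]$ for the class of $b$ in
$F^n/\Gamma^\perp$, and let $\cI$ be the image of $B\Gamma$ in this quotient.
It is a submodule of $\fp^{-k}\Gamma^\perp/\Gamma^\perp\cong(\cO/\fp^k)^n$. By
\eqref{Amb}, $A^\natural(a,b)$ vanishes unless $a\in\Gamma$. For $a\in\Gamma$,
it is bounded by the measure of the set of $u\in\cO^\times$ such that
$$[b]=-u^2[Ba].$$
If this set is not empty, then $[b]$ and $[Ba]$ generate the same cyclic
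submodule $C\cong\cO/\fp^j$ of $\cI$, and $u^2$ is determined modulo $\fp^j$.
The kernel of squaring on $(\cO/\fp^j)^\times$ has order at most
$[\cO^\times:\cO^{\times2}]\ll1$. So the set has measure $\ll|C|^{-1}$.
Therefore
$$A^\natural(a,b)\ll\sum_{C\subset\cI\text{ cyclic}}|C|^{-1}\,
1_{\Lambda_C}(a)\,1_{\Lambda'_C}(b),$$
where $\Lambda_C:=\{a\in\Gamma:[Ba]\in C\}$ and $\Lambda'_C:=\{b:[b]\in C\}$.
These lattices satisfy $\fp^k\Gamma\subset\Lambda_C\subset\Gamma$ and
$\Gamma^\perp\subset\Lambda'_C\subset\fp^{-k}\Gamma^\perp$, so they lie in the
required range. Moreover $w_C=|C|^2/|\cI|$.

Each $C$ has at least $|C|/2$ generators. Hence
$$\sum_C|C|^{-1}w_C=|\cI|^{-1}\sum_C|C|\leq2 .$$
The number of elements of $\cI$ killed by $\fp^j$ is at most
$\min(|\cI|,q^{jn})\leq|\cI|^{1/2}q^{jn/2}$. So there are at most
$2|\cI|^{1/2}q^{j(n/2-1)}$ cyclic submodules of order $q^j$. Consequently
$$\sum_C|C|^{-1}w_C^{1/2}=|\cI|^{-1/2}\sum_C1\leq
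2\sum_{j=0}^kq^{j(n/2-1)}\ll k\,q^{k(n/2-1)}.$$
This proves Theorem \ref{Test}, and with it Theorems \ref{Main} and
\ref{Goal}. \qed

\end{document}
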